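\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{sss}[thm]{}

\newcommand{\zz}{\mathbb Z}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\coLie}{\operatorname{coLie}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Koszulity of Milnor Rings in Positive Characteristic}
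\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove the Koszulity conjecture for Galois cohomology, in any given weight and
for all but finitely many primes, for all fields of a given positive characteristic. More
precisely, let $F$ be a field of characteristic $p$ containing a primitive $\ell$-th root of
unity. If $p$ has order at least $n^2$ modulo $\ell$, then $K^M_*(F)/\ell$ is Koszul in
weights $\leq n$. In the same range the Steinberg ideal has a linear resolution, and
$K^M_*(F)/\ell$ is the cohomology of the Lie coalgebra of multiple polylogarithms.
\end{abstract}

\section{Introduction}

Let $F$ be a field containing a primitive $\ell$-th root of unity, $\ell$ a prime. By the
theorem of M.\,Rost and V.\,Voevodsky \cite{Vo}, the Galois cohomology ring
$H^*(F,\zz/\ell)$ is the Milnor ring $A=K^M_*(F)/\ell$. Its generators and relations are
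therefore known. This paper is about the syzygies among these relations.

L.\,Positselski and A.\,Vishik \cite{PV} conjectured that $A$ is a Koszul algebra, that is,
$$
\Tor^A_{i,j}(\zz/\ell,\zz/\ell)=0\quad\text{for }i\neq j .
$$
We call $j$ the weight. The conjecture is equivalent to the $K(\pi,1)$-property of mixed
Tate motives with finite coefficients \cite{Po11}. In weights $\leq 3$ it only says that $A$
is quadratic. The published cases known to us concern fields whose Galois cohomology can be
written down, such as local and global fields \cite{Po14} and fields with Galois groups of
elementary type \cite{MPQT}.

Here we treat arbitrary fields of characteristic $p>0$, in particular function fields of any
dimension. We show that the conjecture holds in all weights $j\leq n$ as soon as the order of
$p$ modulo $\ell$ is at least $n^2$ (Corollary \ref{main-cor}). For given $p$ and $n$ this
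excludes a finite set of primes, which does not depend on $F$. In the same range we prove the
stronger conjecture of \cite{Po05} that the Steinberg ideal has a linear resolution over the
exterior algebra. Both follow from Theorem \ref{main}, a mod $\ell$ form of the conjecture of
A.\,Goncharov \cite{Go95} that motivic cohomology is computed by polylogarithms. We do not
obtain the whole Koszulity conjecture: our argument says nothing in characteristic zero, or
in weights that are large compared with $\ell$.

In \S\ref{S2} the field is infinite, of any characteristic. We consider the Lie coalgebra $P$
spanned by the symbols of iterated integrals. We construct a Chern character from the
$K$-theory spectrum of $F$ to the cochain complex of $P$, compatible with tensoring by lines
(Theorem \ref{ch}). It comes from a total Chern class viewed as an infinite loop map, as in
\cite{BLLMM}, and is built by obstruction theory along the rank filtration of J.\,Rognes
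\cite{Ro}. The vanishing theorem of S.\,Galatius, A.\,Kupers and O.\,Randal-Williams
\cite{GKRW} leaves one obstruction in each weight. The idea that the homology group carrying
this obstruction consists of polylogarithms is due to A.\,Kupers, D.\,Rudenko and I.\,Sierra
\cite{KRS}, who work with rational coefficients. We prove what we need modulo $\ell$ directly,
using the symbols of Aomoto polylogarithms \cite{BGSV,Go13}.

In \S\ref{S3} we use the Frobenius endomorphism twice. First, it shows that $P$ becomes cofree
when logarithms are factored out (Proposition \ref{free}). This argument builds on the
quasi-shuffle relations of D.\,Rudenko \cite{Ru} and on a cobracket computation of
S.\,Charlton, H.\,Gangl, D.\,Radchenko and D.\,Rudenko \cite{CGRR}, who separate weights by
extracting square roots. Second, it shows that every syzygy of $A$ over the exterior algebra
lifts to $K$-theory (Proposition \ref{onto}). The Chern character then carries the syzygy
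to $P$, where it has to be linear.

\section{Polylogarithmic Chern Classes}
\label{S2}

Fix $n\geq 2$ and a prime $\ell>n$, and put $k=\zz/\ell$. Let $F$ be an infinite field,
$V=F^*\otimes k$, and $[a]\in V$ the class of $a\in F^*$. As $\ell$ is odd, $[-1]=0$, and
$A=K^M_*(F)/\ell$ is the quotient of the exterior algebra $\Lambda=\Lambda(V)$ by the elements
$[a]\wedge[1-a]$. Homology has coefficients in $k$, and tensor products over algebras are
derived.

\subsection{Lie coalgebras}

\begin{sss}
\label{conv}
Our algebras are graded, with $k$ in degree zero, and our Lie coalgebras are positively
graded. Unless stated otherwise we disregard degrees $>n$. Only the symmetric groups $S_j$
with $j\leq n<\ell$ then occur, so the dictionary of characteristic zero applies. In
particular, $E_\infty$-algebras, commutative dg algebras and, in the connective case,
simplicial commutative algebras have the same homotopy theory.

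The indecomposables of a connected commutative Hopf algebra form a Lie coalgebra. For the
space $T(M)$ of words in $M$, with the shuffle product and the deconcatenation coproduct, this
is the cofree Lie coalgebra $\coLie(M)$.

For a Lie coalgebra $L$ with cobracket $\delta$, let $C(L)$ be its cochain algebra, with
$C^i(L)=\Lambda^iL$. Let $H^i(L)_j$ be the part of degree $j$ of its cohomology. Recall that
$L$ is cofree if and only if $H^2(L)=0$, and then $H^i(L)=0$ for all $i\geq2$.
\end{sss}

\begin{lem}
\label{SW}
A graded quotient of a cofree Lie coalgebra is cofree.
\end{lem}

\begin{proof}
A quotient of $\coLie(M)$ is the filtered union of the images $L_\alpha$ of
$\coLie(M_\alpha)$, where $M_\alpha\subset M$ is graded and finite-dimensional. The dual of
$L_\alpha$ is a graded subalgebra of the free Lie algebra on $M_\alpha^*$ taken modulo degrees
$>n$. Its preimage in the free Lie algebra is free by the Shirshov--Witt theorem
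\cite[Ch.\,2]{Re}. Hence $H^2(L_\alpha)$ vanishes in degrees $\leq n$. Cohomology commutes
with filtered unions.
\end{proof}

\subsection{Iterated integrals}

\begin{sss}
\label{II}
An element of $V^{\otimes m}$ is said to have weight $m$. It is {\it integrable} if it is
killed by the multiplication $V\otimes V\to A_2$ applied to any two adjacent factors. Shuffle
products of integrable elements are integrable.

Choose any function $\tau:F\to V$. Put $\langle a,b\rangle=[a-b]$ for $a\neq b$, and
$\langle a,a\rangle=\tau(a)$. The symbols of iterated integrals are defined by
$I(a_0;\emptyset;a_1)=1$ and
$$
I(a_0;a_1,\dots,a_m;a_{m+1})=\sum_{i=1}^m I(a_0;a_1,\dots,\widehat{a_i},\dots,a_m;a_{m+1})
\otimes\bigl(\langle a_i,a_{i+1}\rangle-\langle a_i,a_{i-1}\rangle\bigr).
$$
We use the following standard properties \cite{Ch,Go05}. The symbols are integrable. The map
$w\mapsto I(a;w;b)$ respects shuffle products, and $I(a;w;a)=0$ for $w\neq\emptyset$. In
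$\coLie(V)$ one has
\begin{equation}
\label{path}
I(a;w;b)=I(c;w;b)-I(c;w;a),
\end{equation}
and the cobracket of $I(a_0;a_1,\dots,a_m;a_{m+1})$ is
\begin{equation}
\label{cobr}
\sum_{0\leq i<j\leq m} I(a_0;a_1,\dots,a_i,a_{j+1},\dots,a_m;a_{m+1})\wedge
I(a_i;a_{i+1},\dots,a_j;a_{j+1}),
\end{equation}
where the term $i=0$, $j=m$ is omitted. For independent variables $a_i$ these properties come
from identities with integer coefficients among words in the letters
$\langle a_i,a_j\rangle$. Integrability uses only the relations $xy+yz+zx=0$ for the three
letters attached to a triple of points. So everything remains true over $k$, and for points
that need not be distinct.
\end{sss}

\begin{sss}
\label{aff}
In weights $\geq2$ the class of $I(a;w;b)$ in $\coLie(V)$ does not depend on $\tau$. Indeed,
let $a\neq b$. If $w$ neither begins with $a$ nor ends with $b$, the recursion shows that
$\tau$ cancels out. Modulo shuffle products, every word of length $\geq 2$ is a combination of
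such words.

It follows that this class is invariant under the substitutions $x\mapsto\lambda x+\mu$. With
a suitable change of $\tau$, such a substitution adds $[\lambda]$ to every
$\langle a,b\rangle$, which has no effect on the recursion.
\end{sss}

\begin{sss}
\label{P}
Let $P\subset\coLie(V)$ be the span of the symbols of weights $1,\dots,n$. It is a Lie
subcoalgebra by (\ref{cobr}), and $P_1=V$. Since $P$ is contained in $\coLie(V)$,
\begin{equation}
\label{H1}
H^1(P)_j=0\quad\text{for }j\geq2 .
\end{equation}
Regard $\Lambda$ and $A$ as dg algebras with zero differential, with weight $j$ in
cohomological degree $j$. As $P_2$ is integrable, we have morphisms of dg algebras
$$
\Lambda\longrightarrow C(P)\longrightarrow A,
$$
the second of which is the identity on $V$ and kills $P_j$ for $j\geq2$.
\end{sss}

\begin{lem}
\label{line}
Let $S\subset F$ be finite. Let $w$ be an integrable element over $F(t)$, of positive weight,
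whose letters lie in $V\oplus\bigoplus_{c\in S}k\cdot[t-c]$. Then for
$a,b\in F\setminus S$ the class of $w(b)-w(a)$ in $\coLie(V)$ belongs to $P$.
\end{lem}

\begin{proof}
A product of two letters lies in $A_2\oplus\bigoplus_cV\cdot[t-c]\subset K^M_2(F(t))/\ell$.
This sum is direct, as one sees by taking residues, and $[t-c][t-c']$ lies in its second part.

Grade words by the number of non-constant letters, and let $w_r$ be the top component of $w$.
Integrability of $w$ implies two things. First, $w_r$ is unchanged when a constant letter is
moved past an adjacent non-constant one. Second, it is killed by multiplying two adjacent
constant letters. Hence $w_r$ is a sum of shuffle products of integrable elements of $T(V)$
with words $[t-c_1]\otimes\dots\otimes[t-c_r]$.

Such a word is the top component of the integrable element $I(a;c_1,\dots,c_r;t)$. By
induction on $r$, the element $w$ is a sum of shuffle products of elements of $T(V)$ with
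symbols $I(a;c_1,\dots,c_s;t)$. Modulo products only a constant term and a combination of
these symbols remain. Now put $t=a$ and $t=b$.
\end{proof}

\subsection{Homology of the Steinberg module}

\begin{sss}
Let $2\leq m\leq n$, $U=F^m$ and $G=GL(U)$. Let $X$ be the set of complete flags
$U_1\subset\dots\subset U_m=U$. The Steinberg module $\St\subset k[X]$ is the common kernel of
the maps forgetting one of $U_1,\dots,U_{m-1}$. By the Solomon--Tits theorem it is the only
homology of the complex of flags. It is spanned by the apartments, that is, by the alternating
sums of the $m!$ flags defined by a basis.

Let $\chi_i$ be the character of the Borel subgroup on $U_i/U_{i-1}$, viewed as a class in
$H^1(-,V)$. The cup product $\chi_1\cdots\chi_m$ and Shapiro's lemma give a map
$$
s_m:H_m(G,\St)\longrightarrow H_m(G,k[X])\longrightarrow V^{\otimes m}.
$$
\end{sss}

\begin{prop}
\label{symbol}
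The image of $s_m$ in $\coLie(V)$ is contained in $P$.
\end{prop}

We need two lemmas. Call a square matrix $y$ of size $m+1$ {\it generic} if all its minors of
size $\leq m$ are non-zero. For $\pi,\rho\in S_{m+1}$ let $y_i(\pi,\rho)$ be the minor with
rows $\pi(1),\dots,\pi(i)$ and columns $\rho(1),\dots,\rho(i)$. The Aomoto symbol is
$$
\Omega(y)=\sum_{\pi,\rho}\sgn(\pi\rho)\,[y_1(\pi,\rho)]\otimes\dots\otimes[y_m(\pi,\rho)].
$$

\begin{lem}
\label{aomoto}
For generic $y$, the class of $\Omega(y)$ in $\coLie(V)$ belongs to $P$.
\end{lem}

\begin{proof}
We first check that $\Omega(y)$ is integrable over any field. Consider the factors $i$ and
$i+1$, and fix $\pi$ and $\rho$ outside $\{i,i+1,i+2\}$. Let $D$ be the preceding minor, with
$D=1$ for $i=1$, and let $z$ be the corresponding $3\times3$ Schur complement. We must
alternate the product $[Dz_{11}]\cdot[D(z_{11}z_{22}-z_{12}z_{21})]$ over $S_3\times S_3$.

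The terms containing $[D]$ cancel. Put $u=z_{11}z_{22}/z_{12}z_{21}$. Alternation over
$S_2\times S_2$ gives
$$
[u][1-u]+[z_{11}z_{22}][z_{12}z_{21}].
$$
The first summand is zero in $A_2$. The second is a sum of four terms, each involving only one
row or only one column, so its full alternation vanishes.

A minor is a polynomial of degree $\leq1$ in each entry. By Lemma \ref{line}, the class of
$\Omega(y)$ in $\coLie(V)/P$ is the same for two generic matrices that differ in one entry. As
$F$ is infinite, any two generic matrices are joined by a chain of such steps, passing through
a sufficiently general third matrix. So the class does not depend on $y$. It changes sign when
two rows are exchanged, and therefore it is zero.
\end{proof}

Let $g=(W_1\subset\dots\subset W_m)$ be a flag in a vector space $W$, with $\dim W_i=i$. Let
$C_s(g)$ be spanned by the tuples $(h_0,\dots,h_s)$ of linear forms on $W$ such that any $i$
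of them, $i\leq m$, restrict to a basis of $W_i^*$. With the usual differential, $C_*(g)$ is a
resolution of $k$, since a cycle is the boundary of its cone with a general vertex.

Choose a volume element in each $W_i$, and let $\Delta_i(h_1,\dots,h_i)\in V$ be the class of
the resulting determinant. Put $\omega_0=1$, and for $1\leq i\leq m$ put
$$
\eta_i(h_1,\dots,h_i)=\sum_{\pi\in S_i}\sgn(\pi)\,\Delta_1(h_{\pi(1)})\otimes\dots\otimes
\Delta_i(h_{\pi(1)},\dots,h_{\pi(i)}),\qquad \omega_i=d\eta_i .
$$

\begin{lem}
\label{cocycle}
The cocycle $\omega_m=\omega_m(g)$ does not depend on the volume elements. Its class in the
cohomology of the stabilizer of $g$ is $\det_{W_1}\cdots\det_{W_m}$, up to a sign depending
only on $m$.
\end{lem}

\begin{proof}
The last factor in $\eta_i$ does not depend on $\pi$, so
$\eta_i=\pm\,\omega_{i-1}\otimes\Delta_i$. Suppose that $\omega_{i-1}$ is independent of the
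choices. Multiplying the volume element of $W_i$ by $\lambda$ changes $\eta_i$ by the cocycle
$\pm\,\omega_{i-1}\otimes[\lambda]$, and so does not change $\omega_i$.

In particular, an element $b$ of the stabilizer fixes $\omega_i$, and
$b\eta_i-\eta_i=\pm\,\omega_{i-1}\otimes\det_{W_i}(b)$. Thus, in the double complex of group
cochains with values in the cochains on $C_*(g)$, the total differential of $\eta_i$ is
$\omega_i\pm\omega_{i-1}\cup\det_{W_i}$. The lemma follows by induction on $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{symbol}]
Write $\chi_i=d_i-d_{i-1}$, where $d_i=\det_{U_i}$ and $d_0=0$, and expand the product
$\chi_1\cdots\chi_m$. A term in which some $d_i$ with $0<i<m$ is missing comes from the
stabilizer of the flag with $U_i$ forgotten. It therefore vanishes on $H_m(G,\St)$. The
remaining terms are
\begin{equation}
\label{terms}
\sum_{r=0}^m(-1)^{m-r}\,(d_1\cdots d_r)(d_r\cdots d_{m-1}).
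\end{equation}

Put $W=U\oplus Fe$, with $G$ acting trivially on $e$. For $f\in X$ let $f^{(r)}$ be the flag
with $W_i=U_i$ for $i\leq r$ and $W_i=U_{i-1}\oplus Fe$ for $r<i\leq m$. The complex
$\bigoplus_{f\in X}\bigcap_rC_*(f^{(r)})$ is a resolution of the $G$-module $k[X]$. By Lemma
\ref{cocycle}, the class (\ref{terms}) is represented on it, up to sign, by the invariant
cocycle $\omega$ with components $\sum_r(-1)^{m-r}\omega_m(f^{(r)})$.

Consider the subcomplex spanned by the elements $\alpha\otimes(h_0,\dots,h_s)$, where $\alpha$
is an apartment and the tuple is allowed for all the flags of $\alpha$. It is a resolution of
$\St$, again by taking cones. Hence the image of $s_m$ lies in the span of the values
$\omega(\alpha\otimes(h_0,\dots,h_m))$.

Let $\alpha$ be defined by the basis $v_1,\dots,v_m$, and put $v_{m+1}=e$. The operation
$f\mapsto\sum_r(-1)^{m-r}f^{(r)}$ takes $\alpha$ to the apartment of $v_1,\dots,v_{m+1}$. So
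the value in question is $\pm\Omega(y)$ for the generic matrix $y=(h_a(v_b))$, and Lemma
\ref{aomoto} applies.
\end{proof}

\subsection{The Chern character}

\begin{sss}
For each of the dg algebras $C=\Lambda$, $C(P)$, $A$, put
$\wt C=\bigoplus_{j\leq n}C_j[2j]$. Thus $\pi_d\wt C_j=H^{2j-d}(C)_j$. These algebras are
connective, and we choose simplicial commutative models for the morphisms
$\wt\Lambda\to\wt C(P)\to\wt A$.

The weight one part of each of them is $V[1]$, with underlying space $BV$. Let $\Pic=BF^*$ be
the groupoid of lines. The map $\Pic\to BV$ and the exponential
$b\mapsto e^b=\sum_{i\leq n}b^i/i!$ define a morphism of augmented algebras
$$
k[\Pic]\longrightarrow\wt\Lambda ,
$$
which induces the identity of $V$ on $\pi_1$. The group $\Pic$ also acts, by tensor product,
on the $E_\infty$-monoid $\Vect=\coprod_mBGL_m(F)$ and on its group completion, the spectrum
$K(F)$.
\end{sss}

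\begin{thm}
\label{ch}
There is a morphism of $k[\Pic]$-modules $\ch:k\otimes K(F)\to\wt C(P)$ such that $\ch(1)=1$.
\end{thm}

The proof is given in \ref{proof-ch}, after the construction of the total Chern class.

\begin{sss}
\label{gkrw}
Let $R=k[\Vect]$, an $E_\infty$-algebra graded by rank. Here we keep all ranks. Let $Q_m$ be
the part of rank $m$ of its derived indecomposables. By \cite[\S6]{GKRW}, for an infinite
field the integral $E_\infty$-homology of $\Vect$ in rank $m\geq2$ vanishes in degrees
$<2m-2$. In degree $2m-2$ it is $\zz/q$ if $m$ is a power of a prime $q$, and zero otherwise.
Consequently,
\begin{equation}
\label{vanish}
H_d(Q_m)=0\ \text{ for }d<2m-2,\qquad H_{2m-2}(Q_m)=0\ \text{ for }2\leq m\leq n .
\end{equation}
\end{sss}

\begin{sss}
Let $B=k\oplus B_1\oplus\dots\oplus B_n$ be a graded simplicial commutative algebra. Let
$\Div(B)$ be the simplicial monoid, under multiplication, of all polynomials
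$$
\sigma^m+c_1\sigma^{m-1}+\dots+c_m,\qquad c_i\in B_i,\quad m\geq0 .
$$
Let $\Th(B)$ be the space of $E_\infty$-maps $\Vect\to\Div(B)$ which take rank to degree. We
call its points {\it theories of Chern classes}.

By adjunction, $\Th(B)$ is also the space of morphisms $R\to B[\sigma]$ of graded
$E_\infty$-algebras over $k[\sigma]$. Here $\sigma$ has grade $1$, and the map
$R\to k[\sigma]$ is the projection to $H_0$. The functor $\Th$ preserves homotopy pullbacks.
Putting $\sigma=0$ gives the top Chern class $R\to B$.

For $B=k\oplus V[1]$ the space $\Div(B)$ is the groupoid consisting of a point and a copy of
$BV$ for each $m\geq1$. The determinant gives a theory $\det\in\Th(k\oplus V[1])$. It is
symmetric monoidal because $[-1]=0$.
\end{sss}

\begin{lem}
\label{discrete}
Let $N$ be a connective complex of weight $j$, where $2\leq j\leq n$, with $\pi_dN=0$ for
$d\geq2j$. Let $k\oplus N$ be the square-zero extension. Then $\Th(k\oplus N)$ is discrete,
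and the top Chern class embeds it into
$\operatorname{Hom}(H_{2j-1}(Q_j),\pi_{2j-1}N)$.
\end{lem}

\begin{proof}
The space $\Th(k\oplus N)$ underlies the spectrum of derivations from $R$ to the
$k[\sigma]$-module $N[\sigma]$. The $\sigma$-adic filtration presents this spectrum as the
limit of a tower whose layers are the mapping spectra $\operatorname{map}(Q_m,N)$, $m\geq j$.
By (\ref{vanish}), the layers with $m>j$ have homotopy only in negative degrees. The layer
$m=j$ has homotopy only in degrees $\leq0$, and its $\pi_0$ is the stated group.
\end{proof}

\begin{prop}
\label{lift}
The map $\Th(\wt C(P))\to\Th(k\oplus V[1])$ is an inclusion of connected components, and its
image contains $\det$.
\end{prop}

\begin{proof}
Put $B=\wt C(P)$, and let $B_{\leq j}$ be its quotient by the weights $>j$. Then
$B_{\leq1}=k\oplus V[1]$. For $j\geq 2$ the algebra $B_{\leq j}$ is the homotopy fibre, over
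$k$, of a morphism $B_{\leq j-1}\to k\oplus B_j[1]$. By (\ref{H1}), Lemma \ref{discrete}
applies to $N=B_j[1]$. Hence $\Th(B_{\leq j})\to\Th(B_{\leq j-1})$ is an inclusion of
components. This proves the first assertion.

Suppose that $\det$ has been lifted to $B_{\leq j-1}$. Let $P'\subset\coLie(V)$ coincide with
$P$ in weights $<j$, and put
$$
P'_j=\{\xi\in\coLie(V)_j\ |\ \delta\xi\in\Lambda^2P\},\qquad B'=\wt C(P')_{\leq j}.
$$
Every $2$-cocycle of $\coLie(V)$ is a coboundary, so $H^1(P')_j=H^2(P')_j=0$. By Lemma
\ref{discrete} the space $\Th(k\oplus B'_j[1])$ is contractible. Therefore our theory lifts to
some $c\in\Th(B')$.

The algebra $B_{\leq j}$ is the fibre of the projection $B'\to k\oplus(P'_j/P_j)[2j-1]$. By
Lemma \ref{discrete} once more, $c$ lifts to $B_{\leq j}$ provided that the map
$$
\theta:H_{2j-1}(Q_j)\longrightarrow P'_j,
$$
induced on indecomposables by the top Chern class $R\to B'$, takes values in $P_j$.

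The minimal model of $k\oplus V[1]$ is $\wt C(\coLie(V))$, and $B'\to k\oplus V[1]$ induces
the inclusion $P'_j\subset\coLie(V)_j$ on indecomposables. So $\theta$ is induced by the
morphism $R\to k\oplus V[1]$. This morphism is the projection $C_*(BF^*)\to V[1]$ in rank one
and is zero in higher ranks.

We compute $\theta$ on bar constructions. In ranks $\leq n$, a minimal model of $R$ shows that
$k\otimes_Rk$ is the symmetric algebra on $\bigoplus Q_m[1]$. Hence the natural map
$H_{2j}(k\otimes_Rk)_j\to H_{2j-1}(Q_j)$ is surjective. For $k\oplus V[1]$ the corresponding
map is the projection $V^{\otimes j}\to\coLie(V)_j$. It is thus enough to find the image of
\begin{equation}
\label{barmap}
H_{2j}(k\otimes_Rk)_j\longrightarrow V^{\otimes j}.
\end{equation}
The source is $H_{2j}(GL_j(F),D_*)$, where $D_r$ is spanned by the ordered decompositions of
$F^j$ into $r$ non-zero summands. The map (\ref{barmap}) projects $D_*$ onto $D_j[j]$ and
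evaluates $\chi_1\cdots\chi_j$ on the homology of the diagonal torus.

Taking partial sums maps $D_*$ to the complex of flags, which is quasi-isomorphic to $\St[j]$,
and the characters $\chi_i$ extend to the Borel subgroup. So (\ref{barmap}) factors through
$s_j$. By Proposition \ref{symbol} the image of $\theta$ lies in $P_j$, which completes the
induction.
\end{proof}

\begin{sss}{\bf Proof of Theorem \ref{ch}.}
\label{proof-ch}
Put $B=\wt C(P)$. The simplicial group $B_1$ acts on the monoid $\Div(B)$ by
$f(\sigma)\mapsto f(\sigma+b)$. Thus $\Pic$ acts on both $\Vect$ and $\Div(B)$, and hence on
$\Th(B)$. The homotopy fixed points are the equivariant theories.

The theory $\det$ is equivariant. Indeed, its source and target are groupoids, and
equivariance amounts to the formula $\det(\lambda\cdot1_m)=\lambda^m$. The map of Proposition
\ref{lift} is an equivariant inclusion of components. So $\det$ lifts to an equivariant theory
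$c:\Vect\to\Div(B)$.

For $f\in\Div(B)$ of degree $m$, put $e(f)=m+\sum_{i=1}^np_i(f)/i!\in B$, where $p_i$ is the
Newton polynomial expressing the $i$-th power sum in terms of $c_1,c_2,\dots$. Then
$$
e(fg)=e(f)+e(g),\qquad e(f(\sigma+b))=e^b\,e(f),
$$
since these are polynomial identities over $\zz[1/n!]$ in weights $\leq n$. Therefore
$e\circ c$ is an equivariant $E_\infty$-map from $\Vect$ to the additive group of $B$. It
extends to the group completion, and the $k$-linear extension of the resulting map
$K(F)\to B$ is the required morphism. \hfill$\square$
\end{sss}

\section{Milnor Rings in Positive Characteristic}
\label{S3}

From now on $F$ has characteristic $p>0$, and $\ell\neq p$ is a prime such that $p$ has order
at least $n^2$ in $(\zz/\ell)^*$. In particular, $\ell>n^2$. The Frobenius endomorphism of $F$
multiplies $V$ by $p$. So it acts by $p^j$ on elements of weight $j$.

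\subsection{The main theorem}

\begin{thm}
\label{main}
Suppose that $F$ contains a primitive $\ell$-th root of unity. Then the morphism $C(P)\to A$
is a quasi-isomorphism in weights $\leq n$.
\end{thm}

\begin{cor}
\label{main-cor}
Under the same assumption, for all $j\leq n$:
\begin{itemize}
\item[$1)$] $\Tor^A_{i,j}(k,k)=0$ for $i\neq j$;
\item[$2)$] $\Tor^\Lambda_{i,j}(A,k)=0$ for $j\geq i+2$;
\item[$3)$] every integrable element of $V^{\otimes j}$ is a shuffle polynomial in symbols of
iterated integrals with arguments in $F$.
\end{itemize}
\end{cor}

Both statements are proved in \ref{proof-main}. If $F$ is finite, then $\dim V\leq1$ and
$C(P)=\Lambda=A$, so there is nothing to prove. We assume that $F$ is infinite.

\subsection{Polylogarithms modulo logarithms}

Let $\ov P=P/V$, a Lie coalgebra concentrated in weights $2,\dots,n$. The algebra $C(P)$ is
semi-free over $\Lambda$, so
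\begin{equation}
\label{reduce}
C(P)\otimes_\Lambda k=C(\ov P).
\end{equation}

\begin{prop}
\label{free}
The Lie coalgebra $\ov P$ is cofree in weights $\leq n$.
\end{prop}

We will compare $\ov P$ with a quasi-shuffle algebra.

\begin{sss}
\label{QS}
Let $H$ be the vector space spanned by the words $y=(u_1,s_1)\cdots(u_d,s_d)$ with
$u_i\in F^*$ and $s_i\geq1$. Grade it by the {\it length} $|y|=\sum s_i$. It is a Hopf algebra
for deconcatenation and for the quasi-shuffle product $*$, in which two letters merge by the
rule $(u,s),(u',s')\mapsto(uu',s+s')$.

Hoffman's exponential map \cite{Ho} identifies $H$ with the shuffle algebra on the same
alphabet. In lengths $\leq n$ its denominators divide $n!$. So the Lie coalgebra $L$ of
indecomposables of $H$ is cofree in lengths $\leq n$. The rule $(u,s)\mapsto(u^p,s)$ defines
an endomorphism $\varphi$ of $L$.

For a non-empty word $y$ and $r\geq0$, put $a_i=(u_i\cdots u_d)^{-1}$ and
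$$
\Li_r(y)=(-1)^d\,I(0;0^r,a_1,0^{s_1-1},\dots,a_d,0^{s_d-1};1),
$$
where $0^r$ denotes $r$ zeros. This symbol has weight $r+|y|$.
\end{sss}

\begin{lem}
\label{stuffle}
For non-empty words $y$ and $y'$ one has $\Li_r(y*y')=0$ in $\coLie(V)$.
\end{lem}

\begin{proof}
For small complex $u_i$ the corresponding iterated integrals satisfy
$$
\sum_{r\geq0}\Li_r(y)\,x^r=\sum_{0<m_1<\dots<m_d}\ \prod_{i=1}^d\frac{u_i^{m_i}}{(m_i+x)^{s_i}},
$$
as one sees by integrating $t^x$ term by term. These series multiply by the quasi-shuffle rule
(cf. \cite[\S3]{Ru}). Hence
$$
\Li_r(y*y')=\sum_{r'+r''=r}\Li_{r'}(y)\Li_{r''}(y').
$$
By the linear independence of iterated integrals \cite{Ch}, the same holds for the symbols,
computed with $\tau(0)=0$. This is an identity with integer coefficients among words in the
independent letters $[u_i]$ and $[1-\prod_{i\in J}u_i]$, where $J$ runs over the non-empty
sets of indices.

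Now substitute elements of $F^*$ for the $u_i$, and put $[0]=0$. Since
$a_i-a_j=a_i(1-u_i\cdots u_{j-1})$, where $a_{d+1}=1$, we obtain the symbols of \ref{II} for
$\tau(a)=[a]$. By \ref{aff} the choice of $\tau$ is immaterial.
\end{proof}

\begin{sss}
Let $D_e\subset\ov P$ be the span of the $\Li_r(y)$ with $|y|\leq e$, so that $D_0=0$. By
\ref{aff}, any symbol $I(0;0^r,b_1,\dots,b_e;z)$ lies in $D_e$. Moreover,
\begin{equation}
\label{drop}
\ov P_e\subset D_{e-1}.
\end{equation}
Indeed, in $I(a;b_1,\dots,b_e;b)$ we can move the initial point to $b_1$ by (\ref{path}), and
then translate $b_1$ to $0$. Put $E=\bigoplus_eD_e/D_{e-1}$. This space is graded by length
and by weight.
\end{sss}

\begin{lem}
\label{deconc}
The filtration $D$ is compatible with the cobracket, and in $E$ one has
$$
\delta\Li_r(y)=\sum_{y=y'y''}\ \sum_{r'+r''=r}\Li_{r''}(y'')\wedge\Li_{r'}(y'),
$$
where $y'$ and $y''$ are non-empty.
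\end{lem}

\begin{proof}
We sort the terms of (\ref{cobr}) by the left end point of the second factor.

Suppose that this point is one of the $r+1$ initial zeros. If the right end point is also
zero, the term vanishes. If the right end point is $a_1$ or the final point $1$, one of the
factors is an integral of zeros, which vanishes in $\ov P$. If it is $a_i$ with $1<i\leq d$,
then rescaling the second factor by $a_i^{-1}$ gives exactly the terms in the statement.

Otherwise the left end point is $a_1$ or a later point. Let $e$ be the weight of the second
factor. Then the first factor lies in $D_{|y|-e}$, and the second lies in $D_{e-1}$ by
(\ref{drop}). So the term has total length $<|y|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{free}]
By Lemma \ref{stuffle}, the formula $\Phi(y)=-\sum_{r\leq n-|y|}\Li_r(y)$ defines a linear map
$\Phi:L\to E$ preserving length. By Lemma \ref{deconc},
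\begin{equation}
\label{almost}
\delta\circ\Phi=\operatorname{pr}\circ\,\Lambda^2\Phi\circ\delta,
\end{equation}
where $\operatorname{pr}$ is the projection to weights $\leq n$. Let $\varphi$ act by $p^j$ on
elements of weight $j$ in $E$. Then $\Phi$ commutes with $\varphi$.

Consider the cofree Lie coalgebra $\coLie(E)$ on the vector space $E$, in lengths $\leq n$ and
with no restriction on the weight. Let $\pi:\coLie(E)\to E$ be the projection. The map $\Phi$
lifts uniquely to a morphism of Lie coalgebras $L\to\coLie(E)$, and this morphism commutes with
$\varphi$. Its image $L'$ is cofree in lengths $\leq n$ by Lemma \ref{SW}.

The weights occurring in $\coLie(E)$ lie between $2$ and $n^2$. By our assumption on $\ell$,
the corresponding eigenvalues of $\varphi$ are distinct. Since $L'$ is stable under $\varphi$,
it is graded by weight.

Let $L'_{\leq n}$ be its part of weight $\leq n$. The image of $\pi:L'_{\leq n}\to E$ contains
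every weight component of every $\Phi(y)$, so this map is surjective. It is a morphism of Lie
coalgebras by (\ref{almost}). Its composition with the canonical morphism $E\to\coLie(E)$ has
the same projection to $E$ as the inclusion of $L'_{\leq n}$, and so equals this inclusion.
Thus $\pi:L'_{\leq n}\to E$ is an isomorphism.

In $C(E)$ the length never exceeds the weight. Therefore $H^2(E)_j=H^2(L')_j=0$ for $j\leq n$.
The filtration $D$ is finite, so $H^2(\ov P)_j=0$ as well.
\end{proof}

\subsection{Syzygies of the Milnor ring}

We now assume that $F$ contains a primitive $\ell$-th root of unity. By (\ref{reduce}), the
morphism $C(P)\to A$ induces maps
\begin{equation}
\label{compare}
H^{j-s}(\ov P)_j\longrightarrow\Tor^\Lambda_{s,j}(A,k).
\end{equation}

\begin{prop}
\label{onto}
The maps {\rm(\ref{compare})} are surjective for all $s$ and all $j\leq n$.
\end{prop}

\begin{proof}
Both sides vanish for $s>j$, so let $s\leq j$. Put $\mathcal O=k[\Pic]$ and
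$M=k\otimes K(F)$. We first describe their homotopy in degrees $\leq2n$. In this description
$\Lambda$ and $A$ are not truncated.

The ring $\pi_*\mathcal O=H_*(F^*,k)$ is the tensor product of $\Lambda$ with a divided power
algebra on a generator $\beta$ of $H_2(\mu_\ell,k)$ \cite[V.6]{Br}. In our range it equals
$\Lambda[\beta]$.

The map from the mod $\ell$ Moore spectrum to $k$ is an isomorphism on homotopy in degrees
$\leq2\ell-4$, and $2n\leq2\ell-4$. So in our range $\pi_*M=K_*(F,\zz/\ell)$. By the
Rost--Voevodsky theorem, the $E_2$-term of the multiplicative motivic spectral sequence for
this ring is a polynomial ring over $A$ on one generator \cite[VI.4]{We}. This generator
detects the Bott element, which is the image of $\beta$, and $A$ is generated by classes from
$K_1(F)$. Hence the spectral sequence collapses, and $\pi_*M=A[\beta]$ as a module over
$\Lambda[\beta]$.

Consider the spectral sequence of the bar construction,
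$$
E^2_{s,t}=\Tor^{\pi_*\mathcal O}_{s,t}(\pi_*M,k)\ \Longrightarrow\
\pi_{s+t}(M\otimes_{\mathcal O}k).
$$
For $t\leq2n$, the inclusions of $\Lambda$ and $A$ identify $E^2_{s,t}$ with
$\Tor^\Lambda_{s,t}(A,k)$. The Frobenius endomorphism acts on the spectral sequence, and on
this group it acts by $p^t$.

A differential $d^r$ leaving $E^r_{s,j}$ has target $E^r_{s-r,\,j+r-1}$, where
$2\leq r\leq s\leq n$. Since $p^{r-1}\neq1$ in $k$, the differential is zero. Thus every
element of $E^2_{s,j}$ is a permanent cycle.

By Theorem \ref{ch} we have morphisms
$$
M\otimes_{\mathcal O}k\longrightarrow\wt C(P)\otimes_{\wt\Lambda}k\longrightarrow
\wt A\otimes_{\wt\Lambda}k .
$$
Project the last two terms to weight $j$. On $\pi_{s+j}$ the second arrow then becomes
(\ref{compare}). The spectral sequence of the last term is concentrated in the row $t=j$,
where it equals $\Tor^\Lambda_{*,j}(A,k)$.

The map $\pi_*\mathcal O\to\pi_*\wt\Lambda$ is the identity on $V$, and $\pi_*M\to\pi_*\wt A$
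takes $1$ to $1$. By linearity these maps restrict to the identity on $\Lambda$ and on $A$ in
weights $\leq n$. So the composition induces the identity on $E^2_{s,j}$. As this group
consists of permanent cycles, the composition is surjective on $\pi_{s+j}$. Hence so is
(\ref{compare}).
\end{proof}

\begin{sss}{\bf Proof of Theorem \ref{main} and Corollary \ref{main-cor}.}
\label{proof-main}
Let $Z$ be the cone of $C(P)\to A$, a dg module over $\Lambda$. It is acyclic in weights $0$
and $1$. Let $2\leq j\leq n$, and suppose that it is acyclic in weights $<j$. Then $Z$ and
$Z\otimes_\Lambda k$ have the same cohomology in weight $j$.

The complex $Z\otimes_\Lambda k$ is the cone of $C(\ov P)\to A\otimes_\Lambda k$. By
Proposition \ref{free}, the source has cohomology of weight $j$ only in degree $1$. By
Proposition \ref{onto}, the map is surjective on cohomology. Hence $H^i(Z)_j=0$ for $i\neq0$.
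Finally, $H^0(Z)_j$ embeds into $H^1(P)_j$, which is zero by (\ref{H1}). This proves the
theorem.

The bar construction of $C(P)$ has cohomology only in degree zero, where it is a Hopf algebra
with indecomposables $P$. By the theorem, the same holds for $k\otimes_Ak$ in weights $\leq n$.
The cohomology of $k\otimes_Ak$ in degree $j-i$ and weight $j$ is $\Tor^A_{i,j}(k,k)$, which
gives 1).

The cohomology in degree zero is the algebra of integrable elements. The symbols of iterated
integrals span its indecomposables and so generate it, which gives 3). Assertion 2) follows
from Propositions \ref{free} and \ref{onto}. \hfill$\square$
\end{sss}

\end{document}
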